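\documentclass{amsart}
\usepackage{amsmath,amssymb,stmaryrd,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cur}[1]{\llbracket #1 \rrbracket}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title[The intrinsic flat closure of Riemannian manifolds]{The intrinsic flat closure of Riemannian manifolds and the limits of their eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every integral current space of dimension at least two is an intrinsic flat limit of Riemannian manifolds. The John ellipsoids of the tangent norms define a volume and a linear Laplace operator on the space. This volume is the smallest possible limit of the volumes of approximating manifolds. Along sequences that attain it, the min-max values of the operator are the largest possible limits of the eigenvalues, and one sequence attains all of them at once. It follows that the limits without loss of volume are characterized by a pointwise condition on the tangent norms. If the space has no boundary and dimension at least three, the sequence can consist of spheres. Every such space is also a limit of manifolds whose scalar curvature tends to $+\infty$.
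\end{abstract}

\maketitle

\section{Introduction}

A notion of convergence for Riemannian manifolds raises two questions: which spaces occur as limits, and what becomes of the analysis on the manifolds in the limit. The Gromov--Hausdorff limits of closed manifolds are the compact length spaces \cite{Ca,FO}. Fukaya \cite{Fu} proved that the eigenvalues of the Laplace operator are upper semicontinuous under measured Gromov--Hausdorff convergence, and Cheeger and Colding \cite{CC} proved that they are continuous in the presence of a lower Ricci bound.

For the intrinsic flat distance of Sormani and Wenger \cite{SW}, the limits are integral current spaces. These are rectifiable metric spaces that carry an integral current in the sense of Ambrosio and Kirchheim \cite{AK}. Examples show that a limit can be disconnected \cite{SW} or contain no geodesics \cite{BKS}. We are not aware of an earlier description of all limits, with or without the requirement that the volumes converge to the mass of the limit.

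The spectral question was taken up by Portegies \cite{P}. He defined a Dirichlet energy on every integral current space and proved that its min-max values are upper semicontinuous when no volume is lost. The tangent spaces are only normed, so this energy need not be quadratic, and he notes that even Finsler spaces have no evident canonical Laplacian. It also remained unknown whether his bound is attained by manifolds when the limit is singular.

In this paper we determine the limits, and we find the Laplacian that Riemannian approximation singles out. Let $X=(X,d,T)$ be an integral current space. The ellipsoid of largest volume in the unit ball of each tangent space defines a measurable Riemannian metric, which we call the \emph{John metric}. Let $V(X)$ be its volume, counted with multiplicity, and let $0=\lambda_0(X)\le\lambda_1(X)\le\dots$ be the min-max values of its Laplace operator; see Section \ref{se:john}. For a compact Riemannian manifold these are the usual volume and eigenvalues, with Neumann conditions if there is a boundary. Our main result is the following.

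\begin{theorem}\label{th:main}
Let $X=(X,d,T)$ be a nonzero integral current space of dimension $n\ge2$. There are compact, connected, oriented Riemannian $n$-manifolds $M_j$ that converge to $X$ in the intrinsic flat sense and satisfy
\[
\Vol(M_j)\to V(X),\qquad \lambda_k(M_j)\to\lambda_k(X)\quad\text{for every }k.
\]
If $\partial T=0$, the $M_j$ can be taken closed. If moreover $n\ge3$, they can all be taken diffeomorphic to any given closed, connected, oriented $n$-manifold.
\end{theorem}

No compactness, connectedness or regularity is assumed of $X$. The limits in Theorem \ref{th:main} are extremal.

\begin{theorem}\label{th:semi}
Let $n$-dimensional integral current spaces $X_j$ converge in the intrinsic flat sense to a nonzero space $X$. Then $\liminf_j V(X_j)\ge V(X)$. If $V(X_j)\to V(X)$, then
\[
\limsup_{j\to\infty}\lambda_k(X_j)\le\lambda_k(X)\quad\text{for every }k.
\]
\end{theorem}

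Thus $V$ is the lower semicontinuous envelope of Riemannian volume, and $\lambda_k$ is the upper semicontinuous envelope of the $k$th eigenvalue along sequences of least volume. The volume $V(X)$ may exceed the mass $\Mass(T)$. Comparing the two, we obtain all limits without loss of volume.

\begin{corollary}\label{co:vf}
A nonzero integral current space $(X,d,T)$ of dimension $n\ge2$ is an intrinsic flat limit of compact oriented Riemannian manifolds with $\Vol(M_j)\to\Mass(T)$ if and only if $\|T\|$-almost every tangent space has linear coordinates in which
\begin{equation}\label{eq:cond}
\max_i|v_i|\le\|v\|\le(v_1^2+\dots+v_n^2)^{1/2}\quad\text{for all }v.
\end{equation}
\end{corollary}

Such limits need not have Euclidean tangent spaces, and then the bound of Theorem \ref{th:semi} can be strictly smaller than that of \cite{P}.

Gromov \cite{G14} asked what remains of positive scalar curvature in an intrinsic flat limit. Singular limits were constructed in \cite{BKS}, and Krandel and Sweeney \cite{KS} found a smooth limit with negative curvature. We show that, if the volumes are unrestricted, nothing remains.

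\begin{theorem}\label{th:psc}
Every integral current space of dimension $n\ge3$ with $\partial T=0$ is an intrinsic flat limit of closed, connected, oriented Riemannian manifolds $M_j$ with scalar curvature at least $j$.
\end{theorem}

We do not bound the volumes in Theorem \ref{th:psc}, nor the boundary areas in Theorem \ref{th:main}. For a preservation theorem for scalar curvature in dimension three, under hypotheses that include convergence of volumes, see \cite{MY}.

The main difficulty in Theorem \ref{th:main} is the lower bound for the eigenvalues. An approximating manifold can have extra small eigenvalues because it has long parts of small volume, or because it separates sheets that touch in $X$. We map the manifold to a cube in $\ell^\infty_N$ and attach it to a network of thin tubes along a fine lattice in the cube. The network has small volume and serves three purposes. It realizes the distances of the cube, it turns functions on the manifold into Lipschitz functions on $X$, and its cross-sections are chosen so that a Hardy inequality prevents eigenfunctions from concentrating on small sets.

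Several ingredients are due to others. The volume $V$ is Ivanov's inscribed Riemannian volume \cite{Iv}, whose lower semicontinuity is essentially known \cite{Iv,Z}. The maps that we use to calibrate it go back to Burago and Ivanov \cite{BI}, and our test functions in Theorem \ref{th:semi} adapt those of \cite{P}. Changing the topology of a cycle at no cost in volume is an idea from filling theory \cite{G83,Br}; compare \cite{FO}, and see \cite{ABCD} for smooth approximation of cycles inside a fixed manifold. Tunnels are used as shortcuts in \cite{BKS,KS}. The effect of small handles on the spectrum was studied in \cite{CF}, and it is known from homogenization theory that many thin handles produce nonlocal energies \cite{BK}.

The paper is organized as follows. Section \ref{se:back} collects background, and Section \ref{se:john} introduces the John metric. Theorem \ref{th:semi} is proved in Section \ref{se:semi}. In Section \ref{se:param} we parametrize most of a current by a manifold, and in Section \ref{se:approx} we attach the network. The topology is prescribed in Section \ref{se:top}, Theorem \ref{th:psc} is proved in Section \ref{se:psc}, and Section \ref{se:ex} contains examples. The analysis of the tubes and the Hardy inequality are in the appendices.

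\section{Background}\label{se:back}

\subsection{Currents and the intrinsic flat distance}

We use the notation of \cite{AK,SW}. The flat norm $\Fl(S)$ of an integral current is the infimum of $\Mass(U)+\Mass(W)$ over all integral currents with $S=U+\partial W$. The intrinsic flat distance $d_\Fl$ is the infimum of the flat distances over all isometric embeddings into a common complete metric space. We need three known results.

\begin{enumerate}
\item[(F1)] If $X_j\to X$ in the intrinsic flat sense, the spaces embed isometrically into one complete separable metric space in which the currents converge in the flat norm, and hence weakly \cite[Theorem 4.2]{SW}.
\item[(F2)] In a Banach space, integral currents with bounded mass and boundary mass that converge weakly to an integral current converge in the flat norm \cite[Theorem 1.4]{W}.
\item[(F3)] If $R$ is an integral current with compact support in $\R^N$ and $s>0$, then $R=P+Q+\partial S$ with integral currents $P,Q,S$, where $P$ is polyhedral and
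\begin{gather*}
\Mass(P)\le C_N(\Mass(R)+s\Mass(\partial R)),\\
\Mass(Q)\le C_Ns\Mass(\partial R),\qquad \Mass(S)\le C_Ns\Mass(R).
\end{gather*}
If $\partial R$ is polyhedral, so is $Q$ \cite[4.2.9]{Fe}. This applies to metric integral currents by \cite[Theorem 11.1]{AK}.
\end{enumerate}

\subsection{Almost isometries}

Let $f_0,f_1$ be $L$-Lipschitz maps from a compact oriented Riemannian $n$-manifold $M$ to a Banach space. The straight-line homotopy gives
\begin{equation}\label{eq:homot}
\Fl(f_{1\#}\cur{M}-f_{0\#}\cur{M})\le C_nL^n\int_M\|f_1-f_0\|+C_nL^{n-1}\int_{\partial M}\|f_1-f_0\|.
\end{equation}

\begin{lemma}\label{le:almost}
Let $(X,d,T)$ be isometrically embedded in a Banach space $Z$, let $M$ be connected, and let $f:M\to Z$ be $1$-Lipschitz. Suppose that $\delta>0$ and that $d_M(x,y)\le\|f(x)-f(y)\|+\delta$ for all $x,y$ in a nonempty set $A\subset M$. Then, with $h=\delta+2\dist(\cdot,A)$,
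\[
d_\Fl(M,X)\le\Fl(f_\#\cur{M}-T)+C_n\int_Mh+C_n\int_{\partial M}h.
\]
\end{lemma}

\begin{proof}
For $x\in M$ and $z\in Z$ put $d(x,z)=\inf_{y\in A}(d_M(x,y)+\delta+\|f(y)-z\|)$. The two assumptions on $f$ show that this extends the distances of $M$ and $Z$ to a distance on $M\sqcup Z$. Moreover $d(x,f(x))\le h(x)$. Embed $M\sqcup Z$ isometrically into a Banach space, and apply \eqref{eq:homot} to $f$ and the inclusion of $M$.
\end{proof}

\subsection{The John ellipsoid}

The unit ball of a norm on $\R^n$ contains a unique ellipsoid of largest volume. By uniqueness, it depends continuously on the norm. Suppose that it is the Euclidean unit ball. Then $\|v\|\le|v|\le\sqrt n\|v\|$, and there are numbers $c_l>0$ and vectors $\xi_l$ such that
\begin{equation}\label{eq:john}
|\xi_l|=\|\xi_l\|_*=1,\qquad\sum_lc_l\,\xi_l\otimes\xi_l=I,\qquad\sum_lc_l=n,
\end{equation}
where $\|\cdot\|_*$ is the dual norm \cite{Ba}.

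\section{The John metric and its Dirichlet energy}\label{se:john}

Let $X=(X,d,T)$ be a nonzero $n$-dimensional integral current space with completion $\overline X$. By \cite[Theorem 4.5]{AK} and \cite[Lemma 3.3]{P},
\begin{equation}\label{eq:param}
T=\sum_i\theta_i\,\varphi_{i\#}\cur{\chi_{K_i}},
\end{equation}
where the $\theta_i$ are positive integers, the $K_i\subset\R^n$ are compact, and the $\varphi_i:K_i\to\overline X$ are bi-Lipschitz with disjoint images. Moreover, there are norms $s_{i,y}$, continuous in $y\in K_i$, such that $d(\varphi_i(y'),\varphi_i(y))/s_{i,y}(y'-y)\to1$ uniformly as $|y'-y|\to0$. The oriented normed space $(\R^n,s_{i,y})$ is the tangent space at $\varphi_i(y)$. The tangential derivative $du$ of a Lipschitz function $u$ is the derivative of $u\circ\varphi_i$.

\begin{definition}
The John metric $g$ is the inner product on each tangent space whose unit ball is the John ellipsoid. We put
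\[
\mu=\sum_i\theta_i\,\varphi_{i\#}\big(\chi_{K_i}\sqrt{\det g}\,dy\big),\qquad V(X)=\mu(\overline X),\qquad E(u)=\int|du|_g^2\,d\mu,
\]
and
\[
\lambda_k(X)=\inf_{\mathcal U}\ \sup_{0\ne u\in\mathcal U}\frac{E(u)}{\int u^2\,d\mu},
\]
where $\mathcal U$ runs over the $(k+1)$-dimensional subspaces of $L^2(\mu)$ that consist of bounded Lipschitz functions.
\end{definition}

We have $|du|_g\le\|du\|_*\le\sqrt n|du|_g$. In particular, $|du|_g$ is at most the local Lipschitz constant of $u$. If $h$ is bounded and Lipschitz and $F:\overline X\to\R^n$ is Lipschitz, then
\begin{equation}\label{eq:action}
T(h,F)=\int h\det(dF)\,d\mu,
\end{equation}
where the determinant is taken in an oriented $g$-orthonormal basis.

\begin{lemma}\label{le:mass}
We have $\|T\|=m\mu$ with $n^{-n/2}\le m\le1$, and $m=1$ exactly where \eqref{eq:cond} holds in some linear coordinates.
\end{lemma}

\begin{proof}
By \cite[Theorem 9.5]{AK}, $m$ is the maximum of $\det(\xi_1,\dots,\xi_n)$ over covectors with $\|\xi_l\|_*\le1$. A $g$-orthonormal coframe divided by $\sqrt n$ gives the lower bound. Since $|\xi|_g\le\|\xi\|_*$, Hadamard's inequality gives $m\le1$, with equality exactly when there is a $g$-orthonormal coframe with $\|\xi_l\|_*=1$. In the coordinates given by such a coframe, \eqref{eq:cond} holds. Conversely, under \eqref{eq:cond} the unit ball lies between the Euclidean ball and the circumscribed cube. Its John ellipsoid is then the Euclidean ball, and the coordinates form such a coframe.
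\end{proof}

Hence $\Mass(T)\le V(X)<\infty$, and $E$ is comparable to the energy $\int\|du\|_*^2\,d\|T\|$ of \cite{P}. By \cite[Section 4]{P}, the quadratic form $E$ is therefore closable. Its closure defines a self-adjoint Laplace operator on $L^2(\mu)$ with min-max values $\lambda_k(X)$. Our proofs use only the variational definition. A quadratic energy also appears as a tool in \cite[Section 5]{P}, but it is built from the John ellipsoid of the dual ball and differs from $E$.

\section{Semicontinuity of volume and min-max values}\label{se:semi}

We first construct maps that almost calibrate the John volume.

\begin{lemma}\label{le:calib}
Let $\overline X$ lie in a complete metric space $Z$, let $O\subset Z$ be open, let $u^0,\dots,u^k$ be $L$-Lipschitz on $Z$, and let $\epsilon>0$. There are finitely many disjoint compact sets $C_a\subset O$ with $\mu(O\setminus\bigcup C_a)<\epsilon$, and $\sqrt n$-Lipschitz maps $F_a:Z\to\R^n$, such that:
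\begin{enumerate}
\item on every integral $n$-current in $Z$, the Hilbert--Schmidt norm for its John metric satisfies $|dF_a|^2\le n$ almost everywhere;
\item $\det dF_a\ge1-\epsilon$ holds $\mu$-almost everywhere on $C_a$;
\item $u^i=\ell_a^i\cdot F_a+w_a^i$ on $C_a$, where $\ell_a^i\in\R^n$, $|\ell_a^i|\le2L$, and $w_a^i$ is $\epsilon$-Lipschitz on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon'>0$ be small. By the theorems of Lusin and Egorov, as in \cite[Lemma 6.1]{P}, we can cover $O$ up to measure $\epsilon$ by finitely many disjoint compact pieces $C=\varphi(K)\subset O$ of the charts with the following properties, after an orientation-preserving linear change of variables. There is a norm $s$ whose John ellipsoid is the Euclidean ball, and $\varphi$ is $(1+\epsilon')$-bi-Lipschitz from $(K,s)$. The metric $g$ is Euclidean up to a factor $1+\epsilon'$ on $K$. Each $u^i\circ\varphi$ differs on $K$ from a linear function of norm at most $L$ by an $\epsilon'$-Lipschitz function.

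Take $c_l,\xi_l$ as in \eqref{eq:john} for $s$. Extend $(1+\epsilon')^{-1}\xi_l\cdot\varphi^{-1}$ to a $1$-Lipschitz function $\pi_l$ on $Z$, and put $F=\sum c_l\pi_l\xi_l$. Then $F\circ\varphi=(1+\epsilon')^{-1}\mathrm{id}$, which gives (2) and (3). By \eqref{eq:john} and Cauchy--Schwarz, $|\sum c_lt_l\xi_l|^2\le\sum c_lt_l^2$ for all real $t_l$. Hence $\Lip F\le\sqrt n$, and on any integral $n$-current $|dF|^2\le\sum c_l|d\pi_l|_g^2\le n$.
\end{proof}

An $n\times n$ matrix with $|A|^2\le n$ satisfies $|\det A|\le1$, and $\det A=1$ only if $A$ is orthogonal. By compactness, for every $\theta>0$ there is $C_\theta$ such that
\begin{equation}\label{eq:matrix}
|AA^{T}-I|\le\theta+C_\theta(1-\det A)\qquad\text{whenever }|A|^2\le n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:semi}]
By (F1), we may assume that the currents converge weakly in a common space $Z$. Let $\mu_j$ and $E_j$ be the measure and energy of $X_j$. Apply Lemma \ref{le:calib} to an open set $O$. Choose $0<r<\epsilon$ so that the closed $2r$-neighborhoods $N_a$ of the $C_a$ are disjoint and lie in $O$, and let $N_a'$ be the open $r$-neighborhoods. Let $\chi_a:Z\to[0,1]$ be $1/r$-Lipschitz, equal to $1$ on $N_a'$ and to $0$ outside $N_a$. By \eqref{eq:action},
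\begin{equation}\label{eq:calib}
\lim_{j}\sum_a\int\chi_a\det dF_a\,d\mu_j=\sum_aT(\chi_a,F_a)\ge(1-\epsilon)(\mu(O)-\epsilon)-\epsilon.
\end{equation}
As $\det dF_a\le1$, we get $\liminf\mu_j(O)\ge\mu(O)$. This proves the first claim.

Suppose that $V(X_j)\to V(X)$. Then $\mu_j\rightharpoonup\mu$ by the portmanteau theorem. Let $u^0,\dots,u^k$ be bounded Lipschitz functions on $Z$, orthonormal in $L^2(\mu)$, and make the above choices for them with $O=Z$. Below, $C$ and $\omega(\epsilon)$ depend only on $X$ and the $u^i$, and $\omega(\epsilon)\to0$ as $\epsilon\to0$. By \eqref{eq:calib} and weak convergence,
\begin{equation}\label{eq:deficit}
\limsup_j\sum_a\int_{N_a'}(1-\det dF_a)\,d\mu_j\le\omega(\epsilon),\qquad\limsup_j\mu_j\Big(Z\setminus\bigcup_aN_a'\Big)\le\epsilon.
\end{equation}
Define
\[
\hat u^i=u^i+\sum_a\chi_a\,(\ell_a^i\cdot F_a+w_a^i-u^i).
\]
The bracket is $C$-Lipschitz and vanishes on $C_a$. Thus $|\hat u^i-u^i|\le Cr$ and $|d\hat u^i|_g\le C$. For a unit vector $\xi\in\R^{k+1}$ write $u_\xi=\sum\xi_iu^i$, and define $\hat u_\xi$ and $\ell_{a,\xi}$ likewise. On $N_a'$, the function $\hat u_\xi$ differs from $\ell_{a,\xi}\cdot F_a$ by a $C\epsilon$-Lipschitz function. Hence \eqref{eq:matrix} and \eqref{eq:deficit} give, uniformly in $\xi$,
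\[
\limsup_jE_j(\hat u_\xi)\le\sum_a|\ell_{a,\xi}|^2\mu(N_a)+\omega(\epsilon).
\]
On $X$, \eqref{eq:matrix} and Lemma \ref{le:calib} give $\sum_a|\ell_{a,\xi}|^2\mu(C_a)\le E(u_\xi)+\omega(\epsilon)$. Also $\sum_a\mu(N_a\setminus C_a)<\epsilon$, and $\int\hat u_\xi^2\,d\mu_j\to\int\hat u_\xi^2\,d\mu\ge1-\omega(\epsilon)$. Letting $\epsilon\to0$, we find $\limsup\lambda_k(X_j)\le\sup_\xi E(u_\xi)$. Now take the infimum over the $u^i$.
\end{proof}

\section{Parametrization of a current by a manifold}\label{se:param}

From now on $n\ge2$. We choose a dense sequence $x_i$ in $\overline X$ and embed $\overline X$ into $Z=\ell^\infty$ by $x\mapsto(d(x,x_i)-d(x_1,x_i))_i$. We write $\ell^\infty_N$ for $\R^N$ with the maximum norm.

\begin{lemma}\label{le:finite}
For every $\epsilon>0$ there are an isometric copy of some $\ell^\infty_N$ in $Z$, a cube $\Omega=[-\rho,\rho]^N$ in it, and a $1$-Lipschitz map $\pi:\overline X\to\Omega$ with $\Fl(\pi_\#T-T)<\epsilon$.
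\end{lemma}

\begin{proof}
Let $\pi_N$ consist of the first $N$ coordinates, truncated at a level $\rho>\max_{i\le N}\|x_i\|$. It is $1$-Lipschitz, and isometric on $\{x_1,\dots,x_N\}$. The other coordinates of these points are therefore $1$-Lipschitz functions of their images, and we extend them to $1$-Lipschitz functions on $\ell^\infty_N$. Together with the identity in the first $N$ coordinates, they define an isometric embedding $\sigma_N:\ell^\infty_N\to Z$. The $1$-Lipschitz maps $\sigma_N\pi_N$ fix $x_1,\dots,x_N$, so they converge pointwise to the identity of $\overline X$. Thus $(\sigma_N\pi_N)_\#T\to T$ weakly, and (F2) applies.
\end{proof}

By a \emph{rough metric} on a compact manifold we mean a measurable Riemannian metric that is bounded above and below by smooth ones.

\begin{proposition}\label{pr:param}
Let $\pi:\overline X\to\Omega$ be as above and let $\eta>0$. There are a compact oriented $n$-manifold $M_0$ with a rough metric $g_0$ and volume measure $\vol$, a Lipschitz map $f:M_0\to\Omega$, and Borel sets $G\subset M_0$ and $Y\subset\overline X$, such that:
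\begin{enumerate}
\item $\|df(v)\|\le|v|_{g_0}$ for all $v$, at almost every point;
\item for every Lipschitz function $\psi$ on $\Omega$,
\begin{align*}
\int_G(\psi\circ f)^2\,d\vol&=\int_Y(\psi\circ\pi)^2\,d\mu,\\
\int_G|d(\psi\circ f)|_{g_0}^2\,d\vol&=\int_Y|d(\psi\circ\pi)|_g^2\,d\mu;
\end{align*}
\item $\vol(M_0\setminus G)$, $\mu(\overline X\setminus Y)$ and $\Mass(f_\#\cur{M_0}-\pi_\#T)$ are less than $\eta$.
\end{enumerate}
If $\partial T=0$, then $M_0$ is closed and connected. If also $n\ge3$, it can be any given closed, connected, oriented $n$-manifold $\Sigma$.
\end{proposition}

\begin{proof}
Let $\eta'>0$ be small. By the area of a map into $\R^N$ we mean the integral of its Euclidean $n$-Jacobian.

\emph{Step 1: discs.} Keep finitely many charts in \eqref{eq:param}, so that the union $Y$ of their images satisfies $\mu(\overline X\setminus Y)<\eta'$. For each of them, extend $\pi\circ\varphi_i$ to a Lipschitz map $f_i:\R^n\to\R^N$. Cover $K_i$ by finitely many cubes $Q$ with disjoint interiors, whose union exceeds $K_i$ by a set of very small measure. Attach to each $Q$ a collar $\partial Q\times[0,1]$, and map it by the straight-line homotopy from $f_i|_{\partial Q}$ to a piecewise affine interpolant. Such interpolants converge uniformly with bounded Lipschitz constants, so the area of the collar can be made arbitrarily small.

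Take $\theta_i$ copies of each of these discs, and let $G$ be the union of the copies of the sets $K_i\cap Q$. We can arrange that the total area outside $G$ is less than $\eta'$. If $S$ is the sum of the currents defined by the discs, then $R=\pi_\#T-S$ has mass at most $C_N\eta'$. If $\partial T\ne0$, let $M_0$ be the disjoint union of the discs, identified with smooth balls by bi-Lipschitz maps, and skip Step 2.

\emph{Step 2: closing up.} If $\partial T=0$, then $\partial R=-\partial S$ is polyhedral. By (F3) with $s$ small, there is an integral polyhedral chain $P$ with $\partial P=\partial R$ and $\Mass(P)\le C_N\eta'$. Add the simplices of $P$, with multiplicity, to our family of discs. The boundaries of all discs now map into a finite polyhedron $L$ of dimension at most $n-1$. Since $\partial(S+P)=0$, their classes add up to zero in $H_{n-1}(L)$.

Let $L'$ be the union of $L$ and the abstract cone over its $(n-2)$-skeleton. It is $(n-2)$-connected, has dimension at most $n-1$, and the inclusion of $L$ extends to a piecewise affine map $L'\to\R^N$. If $n\ge3$, identify the discs with disjoint balls in $S^n$ by orientation-preserving bi-Lipschitz maps. By the Hurewicz theorem, the boundary classes add up to zero in $\pi_{n-1}(L')$. So the boundary maps extend to a map from the complement of the balls to $L'$. Composing with a degree one map $\Sigma\to S^n$ that is a diffeomorphism over the balls, we obtain $M_0=\Sigma$. If $n=2$, the boundary loops form a null-homologous family in a connected graph. They bound a map from a connected oriented surface to $L'$, and we glue the discs to this surface.

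In both cases the extension can be taken Lipschitz, since finite polyhedra are Lipschitz neighborhood retracts. Its area is zero. The resulting map $M_0\to\R^N$ pushes $\cur{M_0}$ forward to $S+P$, which differs from $\pi_\#T$ by $P-R$.

\emph{Step 3: the metric.} Truncate the coordinates to obtain $f:M_0\to\Omega$. This changes neither the map on $G$ nor $\pi_\#T$, and it increases no area or mass. On $G$, let $g_0$ be the John metric of $X$, transported by the charts. Off $G$, let $g_0$ be the pullback of the Euclidean metric by $f$, plus $t$ times a fixed smooth metric. Then (1) and (2) hold, because Lipschitz maps that agree on a set have the same derivative almost everywhere on it. As $t\downarrow0$, $\vol(M_0\setminus G)$ tends to the area of $f$ outside $G$, which is at most $C_N\eta'$. This gives (3).
\end{proof}

\section{Approximation with convergence of min-max values}\label{se:approx}

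\subsection{Thin tubes and weights on a lattice}

By a \emph{cube} $C$ in a manifold we mean a smoothly embedded copy of $[0,1]^n$, and $\fint_C$ denotes the average with respect to Lebesgue measure on $[0,1]^n$.

Let $M$ be a compact oriented Riemannian $n$-manifold, possibly disconnected, and let $f:M\to\Omega$ be $1$-Lipschitz on each component. Fix $\delta>0$ and finitely many cubes in $M$ with disjoint interiors. Suppose we are given finitely many \emph{edges} $e$, each with an initial cube $C_e$, a different terminal cube $C_e'$, and a weight $w_e>0$. Assume that $\|f(x)-f(y)\|\le\delta$ for $x\in C_e$ and $y\in C_e'$. Put
\begin{align*}
\cE(u)&=\int_M|du|^2+\delta^{-2}\sum_ew_e\fint_{C_e}\fint_{C_e'}|u(x)-u(y)|^2\,dy\,dx,\\
\cN(u)&=\int_Mu^2+2\sum_ew_e\fint_{C_e}u^2.
\end{align*}

\begin{lemma}[attaching tubes]\label{le:tubes}
There are oriented Riemannian manifolds $M_p$, obtained by removing small balls from the interiors of the cubes and joining each $C_e$ to $C_e'$ by thin cylinders of length $\delta$, and maps $f_p:M_p\to\Omega$ that are $1$-Lipschitz on each component, with the following properties as $p\to\infty$.
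\begin{enumerate}
\item $f_{p\#}\cur{M_p}=f_\#\cur{M}$ and $\Vol(M_p)\to\Vol(M)+\sum_ew_e$. The metric near $\partial M$ is unchanged.
\item The radii of the balls and cylinders tend to zero. Outside the removed balls, $f_p=f+o(1)$ and $d_{M_p}\le d_M+o(1)$ uniformly.
\item If $\ell=\liminf_p\lambda_k(M_p)$ is finite, there is a linear map $\xi\mapsto u_\xi$ from $\R^{k+1}$ to $H^1(M)$ with
\[
\cE(u_\xi)\le\ell|\xi|^2,\qquad\int_Mu_\xi^2\le|\xi|^2,\qquad\cN(u_\xi)\ge(1-\delta^2\ell)|\xi|^2.
\]
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{ap:tubes}. Next, let $\rho/\delta$ be an integer and let $\Gamma=\Omega\cap\delta\mathbb Z^N$. For weights $m_v\ge0$ and a function $U$ on $\Gamma$, put
\[
o_v(U)^2=\sum_{w\in\Gamma,\ \|w-v\|=\delta}|U(w)-U(v)|^2,\qquad D(U)=\delta^{-2}\sum_{v\in\Gamma}m_v\,o_v(U)^2.
\]

\begin{lemma}[Hardy inequality]\label{le:hardy}
Let $1\le a\le1/\delta$ and $K=1+2\rho e^{2a\rho}$. Let $b_v\ge0$ be weights on $\Gamma$ with sum $|b|$, and let $\tau$ be a probability measure on $\Gamma$. There are weights $m_v\ge b_v$ with $\sum m_v\le K|b|$ such that for every $U$,
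\[
\sum_vm_vU(v)^2\le\frac{40}{a}D(U)+2K|b|\int U^2\,d\tau.
\]
\end{lemma}

This is proved in Appendix \ref{ap:hardy}. The point is that $K$ does not depend on $\delta$.

\subsection{Construction of the manifolds}

Write $V=V(X)$ and fix $0<\epsilon<1$. Take $N,\Omega,\pi$ from Lemma \ref{le:finite}, and put
\[
A=3^{N+1}+1,\qquad B=(3\rho)^N+4N^2(V+3),\qquad a=40A/\epsilon.
\]
With $K$ as in Lemma \ref{le:hardy}, choose $0<\eta\le\min(\epsilon,V/2)$ such that
\begin{equation}\label{eq:eta}
AKB\eta\max(1,4/V)\le\epsilon.
\end{equation}
Apply Proposition \ref{pr:param} with this $\eta$. Note that $V/2\le\vol(G)\le V$. All these data now stay fixed, while $\delta\to0$ through values for which $\rho/\delta$ is an integer. Constants $C$ may depend on the fixed data, but not on $\delta$.

We first smooth the data. Convolve $g_0$ and $f$ in charts, with one-sided kernels at the boundary, and patch the results with a partition of unity. The terms of the differential in which the partition of unity is differentiated tend to zero uniformly. So by Jensen's inequality, Proposition \ref{pr:param}(1) is preserved up to a factor tending to one, which we absorb into the metric. This gives smooth metrics $g_\delta$, uniformly comparable to $g_0$ and converging to it almost everywhere, and maps $f_\delta:M_0\to\Omega$ with
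\[
\|df_\delta(v)\|\le|v|_{g_\delta},\qquad\|f_\delta-f\|\le\delta/8.
\]

Fix a decomposition of $M_0$ into cubes, by cutting each simplex of a smooth triangulation into $n+1$ cubes. Subdivide these into congruent coordinate cubes $C_i$ of $g_\delta$-diameter at most $\delta/8$. On each $C_i$, the normalized coordinate measure and the normalized volume are comparable, independently of $\delta$. Let $v_i\in\Gamma$ be nearest to the value of $f$ at the center of $C_i$, and define $\alpha:M_0\to\Gamma$ by $\alpha=v_i$ on $C_i$. Then $\|f-\alpha\|<\delta$ and $\|f_\delta-\alpha\|<\delta$. Let $\beta:\overline X\to\Gamma$ be a Borel map with $\|\pi-\beta\|\le\delta/2$. Put
\[
b_v=\eta\delta^N+4N^2\Big[\eta\vol(\alpha^{-1}(v))+\vol(\alpha^{-1}(v)\setminus G)+\mu(\beta^{-1}(v)\setminus Y)\Big].
\]
Then $|b|\le B\eta$. Let $\tau$ be the image under $\alpha$ of the normalized volume on $G$, and let $m_v>0$ be the weights from Lemma \ref{le:hardy}.

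For each $v\in\Gamma$ take a round $n$-sphere $S_v$ of radius $r$, containing a scaled copy $C_v$ of a fixed cube in the unit sphere. By the Poincar\'e inequality, we can choose $r\le\delta^2$ so small that $\Vol(S_v)\le m_v$ and
\begin{equation}\label{eq:node}
\int_{S_v}u^2\le m_v\fint_{C_v}u^2+\delta^2\int_{S_v}|du|^2.
\end{equation}
Let $M^\delta$ be the disjoint union of $(M_0,g_\delta)$ and the $S_v$, and put $f_\delta=v$ on $S_v$. We use two kinds of edges:
\begin{itemize}
\item from $C_v$ to $C_w$ with weight $m_v$, for each ordered pair with $\|v-w\|=\delta$;
\item from $C_i$ to $C_{v_i}$ with weight $\delta\vol(C_i)$, for each $i$.
\end{itemize}
Lemma \ref{le:tubes} yields connected manifolds $M^\delta_p$ with $1$-Lipschitz maps $f^\delta_p$ to $\Omega$.

\begin{proposition}\label{pr:approx}
The manifolds $M^\delta_p$ satisfy
\begin{align}
\limsup_{\delta\to0}\limsup_{p\to\infty}\Vol(M^\delta_p)&\le V+2\epsilon,\label{eq:A}\\
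\limsup_{\delta\to0}\limsup_{p\to\infty}d_\Fl(M^\delta_p,X)&\le2\epsilon,\label{eq:B}\\
\liminf_{\delta\to0}\liminf_{p\to\infty}\lambda_k(M^\delta_p)&\ge\frac{(1-\epsilon)\lambda_k(X)}{1+\epsilon\lambda_k(X)}\quad\text{for every }k.\label{eq:C}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: volume and distance.} The spheres and the edges add a volume of at most $3^N\sum m_v+\delta\vol(M_0)$. Since $\vol(M_0)\le V+\eta$, \eqref{eq:A} follows from \eqref{eq:eta}.

For large $p$, every point $x\in M^\delta_p$ is within distance $3\delta$ of some $S_v$, and then $\|f^\delta_p(x)-v\|\le3\delta$. Since we use the maximum norm, any $v,w\in\Gamma$ are joined by a chain of exactly $\|v-w\|/\delta\le2\rho/\delta$ edges. Crossing a sphere costs at most $4\delta^2+o(1)$. Hence for large $p$,
\[
d(x,y)\le\|f^\delta_p(x)-f^\delta_p(y)\|+C\delta\qquad\text{for all }x,y\in M^\delta_p.
\]
The volumes and boundary areas are bounded independently of $\delta$. By Lemma \ref{le:almost} and \eqref{eq:homot},
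\[
d_\Fl(M^\delta_p,X)\le\Fl(f_\#\cur{M_0}-T)+C\delta\le\eta+\epsilon+C\delta.
\]
This proves \eqref{eq:B}.

\emph{Step 2: passing from $M^\delta$ to $\Omega$.} For $u\in H^1(M^\delta)$ put $U(v)=\fint_{C_v}u$. Jensen's inequality, applied to the edge terms of $\cE$, gives
\begin{gather}
\int_{(M_0,g_\delta)}|du|^2+D(U)\le\cE(u),\label{eq:e1}\\
\sum_vm_v\fint_{C_v}|u-U(v)|^2\le\delta^2\cE(u),\qquad\int_{M_0}|u-U\circ\alpha|^2\,d\vol\le C\delta\,\cE(u).\label{eq:e2}
\end{gather}
Each $C_v$ is the initial cube of fewer than $3^N$ edges. So by \eqref{eq:node} and \eqref{eq:e2},
\begin{equation}\label{eq:e3}
\cN(u)\le(1+C\delta)\int_{(M_0,g_\delta)}u^2+3^{N+1}\sum_vm_vU(v)^2+C\delta^2\cE(u).
\end{equation}
Let $\psi:\Omega\to\R$ be the interpolant of $U$ that is multilinear on each lattice cell. On $\{z\in\Omega:\|z-v\|\le\delta\}$ we have $|\psi-U(v)|\le o_v(U)$ and $\Lip\psi\le2No_v(U)/\delta$. Since $m_v\ge b_v$, it follows that
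\begin{gather}
\int_{M_0}|\psi\circ f-U\circ\alpha|^2\,d\vol\le\frac{\delta^2}{\eta}D(U),\qquad\int_{M_0}|d(\psi\circ f)|^2_{g_0}\,d\vol\le\frac1\eta D(U),\label{eq:e4}\\
\int_{\overline X\setminus Y}|d(\psi\circ\pi)|_g^2\,d\mu\le D(U),\qquad\int_{M_0\setminus G}(U\circ\alpha)^2\,d\vol\le\sum_vm_vU(v)^2.\label{eq:e5}
\end{gather}

\emph{Step 3: the limit $\delta\to0$.} Let $\ell$ be the left side of \eqref{eq:C}, which we may assume to be finite. Pass to a sequence $\delta\to0$ along which it is attained. Let $u^\delta_\xi$ be given by Lemma \ref{le:tubes}(3), and let $U^\delta_\xi$ and $\psi^\delta_\xi$ be associated with it as in Step 2. All three are linear in $\xi$. We take $|\xi|=1$ from now on.

Along a subsequence, $u^\delta_\xi$ converges to some $u_\xi$ weakly in $H^1(M_0)$ and strongly in $L^2(M_0)$, and the quadratic forms $D(U^\delta_\xi)$ converge to some $D_\infty(\xi)$. Since $g_\delta\to g_0$ boundedly almost everywhere, \eqref{eq:e1} gives
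\begin{equation}\label{eq:limenergy}
\int_{M_0}|du_\xi|_{g_0}^2\,d\vol+D_\infty(\xi)\le\ell.
\end{equation}
By \eqref{eq:e2}, $U^\delta_\xi\circ\alpha\to u_\xi$ in $L^2(M_0)$, and $\int u_\xi^2\,d\vol\le1$. Lemma \ref{le:hardy} and the choice of $\tau$ therefore give
\[
H:=\limsup_{\delta\to0}\sum_vm_vU^\delta_\xi(v)^2\le\frac{40\ell}{a}+\frac{4KB\eta}{V}\le\frac{\epsilon\ell+\epsilon}{A}.
\]
By \eqref{eq:e3} we have $1\le\int_{M_0}u_\xi^2\,d\vol+3^{N+1}H$, and by \eqref{eq:e5} we have $\int_{M_0\setminus G}u_\xi^2\,d\vol\le H$. Hence
\begin{equation}\label{eq:limmass}
\int_Gu_\xi^2\,d\vol\ge1-\epsilon-\epsilon\ell.
\end{equation}

\emph{Step 4: test functions on $X$.} By \eqref{eq:e4}, $\psi^\delta_\xi\circ f\rightharpoonup u_\xi$ weakly in $H^1(M_0)$. Apply Mazur's lemma in $H^1(M_0)^{k+1}$. We obtain convex combinations $\Psi^j_\xi$ of the $\psi^\delta_\xi$ with $\delta<1/j$, with coefficients independent of $\xi$, such that $\Psi^j_\xi\circ f\to u_\xi$ strongly in $H^1(M_0)$. The functions $\Psi^j_\xi\circ\pi$ are bounded and Lipschitz on $\overline X$. We estimate them on $Y$ by Proposition \ref{pr:param}(2), and off $Y$ by \eqref{eq:e5} and convexity. With \eqref{eq:limenergy} and \eqref{eq:limmass} we find, uniformly in $\xi$,
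\[
\limsup_jE(\Psi^j_\xi\circ\pi)\le\ell,\qquad\liminf_j\int(\Psi^j_\xi\circ\pi)^2\,d\mu\ge1-\epsilon-\epsilon\ell.
\]
Thus $(1-\epsilon-\epsilon\ell)\lambda_k(X)\le\ell$, an inequality that is trivial if the bracket is not positive. It is equivalent to \eqref{eq:C}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:main}, except for its last sentence]
Take $\epsilon=\epsilon_j\to0$ in Proposition \ref{pr:approx}. Choose $\delta$ and then $p$ so that its three estimates hold up to an error $\epsilon_j$, for all $k\le j$. The resulting manifolds converge to $X$, with $\limsup\Vol(M_j)\le V(X)$ and $\liminf\lambda_k(M_j)\ge\lambda_k(X)$. Theorem \ref{th:semi} gives the opposite inequalities. If $\partial T=0$, the $M_j$ are closed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:vf}]
By Lemma \ref{le:mass}, $\Mass(T)\le V(X)$, with equality exactly when \eqref{eq:cond} holds almost everywhere. If $M_j\to X$ and $\Vol(M_j)\to\Mass(T)$, Theorem \ref{th:semi} forces equality. If equality holds, Theorem \ref{th:main} provides the sequence.
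\end{proof}

\section{Prescribing the topology}\label{se:top}

We remove the handles by surgery along circles. The discs that are glued in must be large in order not to create shortcuts, so we have to prevent them from carrying small eigenvalues.

\begin{proposition}\label{pr:surgery}
Let $M$ be a closed, connected, oriented Riemannian manifold of dimension $n\ge3$, and let $M'$ be obtained from $M$ by surgery along a framed circle $\gamma$. There are metrics on $M'$ that converge to $M$ in the intrinsic flat sense, with convergence of the volume and of every eigenvalue.
\end{proposition}

\begin{proof}
Embed $M$ isometrically in $Z$. Take coordinates $(s,z)\in S^1\times B^{n-1}$ near $\gamma$, and extend $\gamma$ to an $L$-Lipschitz map $h$ from the unit disc $B^2$ to $Z$. Fix $a>0$ and put $\omega(y)=e^{a(|y|^2-1)}$. For small $t$, replace $\{|z|<t\}$ by $H=B^2\times S^{n-2}$ with the metric
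\[
L^2|dy|^2+t^2\omega(y)^{2/(n-2)}g_{S^{n-2}}.
\]
Define $f:M'\to Z$ to be $h(y)$ on $H$, the point $(s,3(|z|-2t)_+z/|z|)$ of $M$ on $\{t\le|z|\le3t\}$, and the identity elsewhere. On the shell $\{t\le|z|\le4t\}$, interpolate between the metrics of $H$ and $M$ by a smooth metric for which $f$ is $1$-Lipschitz, and which is comparable to that of $M$ independently of $t$. Call the result $M'_t$.

As $n\ge3$, we have $f_\#\cur{M'_t}=\cur{M}$, and the volumes of $H$ and of the shell tend to zero. Let $A$ be the rest of $M'_t$. Since $\gamma$ has codimension at least two, $d_{M'_t}\le d_M+o(1)$ on $A$. Moreover, $\dist(\cdot,A)$ is bounded. By Lemma \ref{le:almost}, $M'_t\to M$, and the volumes converge.

Integrating $\operatorname{div}(u^2\omega y)=\omega(2u\,y\cdot\nabla u+2u^2+2a|y|^2u^2)$ over $B^2$ gives
\[
2\int_{B^2}u^2\omega\le\int_{\partial B^2}u^2+\frac1{2a}\int_{B^2}|\nabla u|^2\omega.
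\]
Hence, for $u\in H^1(M'_t)$,
\[
\int_Hu^2\le\frac{L^2}{4a}\int_H|du|^2+Ct^{n-2}\int_{S^1\times S^{n-2}}u(s,t\theta)^2\,ds\,d\theta.
\]
By integration along rays in $z$, the last term is at most
\[
Ct^{n-2}\Big(1+\int_t^1r^{2-n}\,dr\Big)\|u\|^2_{H^1}=o(1)\|u\|_{H^1}^2.
\]

Let $\ell=\liminf_t\lambda_k(M'_t)$, which is finite by Theorem \ref{th:semi}. Restrict the first $k+1$ eigenfunctions to $M'_t\setminus H$, and extend them over $\{|z|<t\}$ by a rescaled extension operator in the variable $z$ that preserves constants. The extensions are bounded in $H^1(M)$. Along a subsequence realizing $\ell$, they converge weakly in $H^1$ and strongly in $L^2$, so their $L^2$ norms on the shell tend to zero. Each unit linear combination of the limits has energy at most $\ell$ and squared norm at least $1-L^2\ell/4a$. Thus $(1-L^2\ell/4a)\lambda_k(M)\le\ell$. Let $a\to\infty$, take a diagonal sequence, and apply Theorem \ref{th:semi}.
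\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:main}]
Take $M_0=\Sigma$ in Proposition \ref{pr:param}. Each $M_j$ is connected and arises from $\Sigma$ and some standard spheres by attaching oriented tubes. It is therefore a connected sum of $\Sigma$ with copies of $S^1\times S^{n-1}$. Surgery along the circle factor of each copy gives back $\Sigma$. Apply Proposition \ref{pr:surgery} finitely many times to each $M_j$, with a total error below $1/j$ in the distance, the volume and the first $j$ eigenvalues.
\end{proof}

\section{Limits of manifolds with positive scalar curvature}\label{se:psc}

We use the necks of Gromov and Lawson \cite{GL}, with the estimates in \cite{Sw}. In a round $n$-sphere with $n\ge3$, a ball of small radius $t$ can be replaced by a neck that ends in a round cylinder. The scalar curvature drops by less than $1$, and the diameter and volume of the neck and the radius of the cylinder tend to zero with $t$.

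\begin{proof}[Proof of Theorem \ref{th:psc}]
Fix $j$. By Lemma \ref{le:finite} and (F3), there is a polyhedral cycle $P$ in some $\ell^\infty_N\subset Z$ with $\Fl(P-T)<1/j$. Choose $r$ with $n(n-1)/r^2\ge j+1$. The cycle $P$ bounds a polyhedral cone, which we subdivide into $(n+1)$-simplices. If these are small enough, the boundary of each is the image of a round sphere of radius $r$ under a $\frac13$-Lipschitz map. We obtain a nonempty finite union $M_0$ of such spheres and a map $f:M_0\to\ell^\infty_N$ with $f_\#\cur{M_0}=P$.

Let $\delta>0$ and let $\{x_a\}$ be a finite set that is $\delta$-dense in every sphere. For $a\ne b$ choose points $x_{ab}$ within $\delta$ of $x_a$, all distinct. For small $t$, precompose $f$ with the $3$-Lipschitz radial maps that collapse each ball $B(x_{ab},2t)$ to its center and are the identity outside $B(x_{ab},3t)$. Replace each $B(x_{ab},t)$ by a neck. Join the necks at $x_{ab}$ and $x_{ba}$ by a cylinder of length $\|f(x_{ab})-f(x_{ba})\|$. Extend $f$ by constants over the necks and by straight segments over the cylinders.

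The resulting manifold $M$ is connected and has scalar curvature at least $j$. The map $f$ is $1$-Lipschitz and $f_\#\cur{M}=P$. On the complement $A$ of the necks and cylinders, $d_M(x,y)\le\|f(x)-f(y)\|+8\delta$ for small $t$. As $t\to0$, the volume of $M\setminus A$ tends to zero and $\dist(\cdot,A)$ stays bounded. By Lemma \ref{le:almost},
\[
d_\Fl(M,X)\le1/j+C_n\delta\Vol(M_0)+o(1).
\]
Since $M_0$ does not depend on $\delta$, the right side can be made less than $2/j$.
\end{proof}

\section{Examples}\label{se:ex}

\subsection{Example: normed tori}

Let $X$ be the quotient of an $n$-dimensional normed space by a lattice. For the $\ell^p$ norm with $2\le p\le\infty$, condition \eqref{eq:cond} holds. So $X$ is a limit of closed Riemannian manifolds without loss of volume.

For the $\ell^1$ norm, the John ellipsoid is a round ball, and the covectors with $|\xi|_g=\|\xi\|_*=1$ are the elements of $\{\pm1\}^n$. By the proof of Lemma \ref{le:mass}, the $\ell^1$ torus is such a limit if and only if there is a Hadamard matrix of order $n$. For $n=3$, every approximating sequence therefore loses a definite amount of volume, while for $n=4$ no volume needs to be lost.

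\subsection{Example: the Finsler bound is not attained}

Take the $\ell^\infty$ norm and a lattice whose dual has only one pair $\pm\zeta$ of shortest nonzero vectors, not parallel to a coordinate axis. The John metric is Euclidean, $\mu=\|T\|$, and $\lambda_1(X)=4\pi^2|\zeta|^2$. The energy of \cite{P} is $\int\|du\|_{\ell^1}^2$, and its first min-max value is attained by Rellich's theorem. If this value were $\lambda_1(X)$, a minimizer would be a Euclidean first eigenfunction whose gradient is almost everywhere parallel to an axis. But the gradients of these eigenfunctions are parallel to $\zeta$. By Theorem \ref{th:semi}, every sequence of manifolds that converges to $X$ without loss of volume thus stays a definite amount below the bound of \cite{P}.

\appendix

\section{Attaching thin tubes}\label{ap:tubes}

\begin{proof}[Proof of Lemma \ref{le:tubes}]
Constants are independent of $p$, and balls refer to the coordinates of the cubes. Put $q=p^2$ and $t=q^{-n/(n-1)}$, so that $q^nt^{n-1}=1$ and $qt\to0$. Divide $[0,1]^n$ into the cells
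\[
Q_{ij}=q^{-1}(pi+j+[0,1]^n),\qquad i,j\in\{0,\dots,p-1\}^n.
\]
Choose distinct points $z_e\in(0,1)^n$. Let $x_{e,ij}\in C_e$ and $x'_{e,ij}\in C_e'$ have the coordinates $q^{-1}(pi+j+z_e)$. For large $p$, the balls of radius $4t$ around these points lie in their cells and are at least $c/q$ apart. Their total volume is $O(t)$.

Remove the balls of radius $t$. Join the hole at $x_{e,ij}$ to the hole at $x'_{e,ji}$, with the indices exchanged, by a cylinder $S^{n-1}(r_et)\times[0,\delta]$. We glue by orthogonal maps compatible with the orientation, and choose $r_e$ so that the cylinder has volume $w_eq^{-n}$. Then $r_e$ is independent of $p$.

In coordinates $z$ centered at a hole, put $f_p(z)=f(3(|z|-2t)_+z/|z|)$ for $t\le|z|\le3t$. Map each cylinder at constant speed to the segment between the values at its ends, and put $f_p=f$ elsewhere. On each shell $\{t\le|z|\le4t\}$, interpolate between the metrics of the cylinder and of $M$ by a smooth metric that is uniformly comparable to $|dz|^2$ and large enough for $f_p$ to be $1$-Lipschitz. The shells cover the original balls with degree one, and the cylinders have one-dimensional images. This gives (1). A shortest path in $M$ meets $O(q)$ of the balls of radius $4t$, and passing one of them costs $O(t)$. This gives (2).

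For (3), pass to a subsequence along which $\lambda_k(M_p)\to\ell$. Let $u_p=u_{p,\xi}$ be the combination of the first $k+1$ orthonormal eigenfunctions with coefficients $\xi$, where $|\xi|=1$. Extend $u_p$ from the shells over the holes by a fixed, rescaled extension operator that preserves constants. The extensions $\tilde u_p$ are bounded in $H^1(M)$. Along a subsequence they converge to some $u=u_\xi$, weakly in $H^1$ and strongly in $L^2$. Let $M_p^\circ$ be the part of $M$ outside the balls of radius $4t$. Since the volume of these balls tends to zero,
\begin{equation}\label{eq:bulk}
\liminf_p\int_{M_p^\circ}|du_p|^2\ge\int_M|du|^2,\qquad\int_{M_p^\circ}u_p^2\to\int_Mu^2,
\end{equation}
and the integral of $u_p^2$ over the shells tends to zero.

Fix $e$. Let $y_{ij}$ and $y'_{ij}$ be the averages of $u_p$ over the boundaries of the holes at $x_{e,ij}$ and $x'_{e,ij}$. Integrate along rays from radius $t$ to radius $c/q$, and then use the trace and Poincar\'e inequalities in $Q_{ij}$. This gives
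\[
\fint_{Q_{ij}}|\tilde u_p-y_{ij}|^2\le C\big(t^{1-n}q^{-1}+q^{n-2}\big)\int_{Q_{ij}}|d\tilde u_p|^2\le Cq^{n-1}\int_{Q_{ij}}|d\tilde u_p|^2.
\]
Multiplying by $q^{-n}$ and summing, we see that the step function with values $y_{ij}$ converges to $u$ in $L^2(C_e)$. Let $Y_i$ be the average of $u$ over the coarse cell $\bigcup_jQ_{ij}$ of side $1/p$. These averages also converge to $u$ in $L^2(C_e)$, so $q^{-n}\sum_{i,j}|y_{ij}-Y_i|^2\to0$. The same holds in $C_e'$, with averages $Y_i'$. Consequently,
\[
\lim_p q^{-n}\sum_{i,j}|y_{ij}-y'_{ji}|^2=\lim_pp^{-2n}\sum_{i,j}|Y_i-Y_j'|^2=\fint_{C_e}\fint_{C_e'}|u(x)-u(y)|^2.
\]
The energy of $u_p$ on the cylinder that starts at $x_{e,ij}$ is at least $w_eq^{-n}\delta^{-2}|y_{ij}-y'_{ji}|^2$. With \eqref{eq:bulk}, this proves $\cE(u)\le\ell$. The bound $\int_Mu^2\le1$ also follows from \eqref{eq:bulk}.

Finally, split $u_p$ on the same cylinder into its cross-sectional average and a remainder. Integrate the former along the axis, and apply the Poincar\'e inequality on the spheres to the latter. Once $r_et\le\delta$, we get
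\[
\int_{\rm cyl}u_p^2\le2w_eq^{-n}y_{ij}^2+\delta^2\int_{\rm cyl}|du_p|^2.
\]
Summing over all cylinders and using \eqref{eq:bulk}, we obtain $1\le\cN(u)+\delta^2\ell$.
\end{proof}

\section{A Hardy inequality on a lattice}\label{ap:hardy}

\begin{proof}[Proof of Lemma \ref{le:hardy}]
It suffices to treat unit point masses $b$ at $v$ and $\tau$ at $w$. The general case follows by adding the resulting weights with coefficients $b_v\tau(\{w\})$.

Let $s=2\rho/\delta$, and choose $v=v_0,\dots,v_s=w$ in $\Gamma$ with $\|v_{i+1}-v_i\|\le\delta$. Put $q=e^{a\delta}$. Let $m$ consist of the mass $1$ at $v_0$ and the masses $\delta q^i$ at $v_i$ for $0\le i<s$. Its total mass is at most $K$. With $\Delta_i=U(v_{i+1})-U(v_i)$, we have $\sum_iq^i\Delta_i^2/\delta\le D(U)$.

Since $a\delta\le1$, we have $\delta/(1-q^{-1/2})\le4/a$. By Cauchy--Schwarz,
\[
|U(v_i)-U(w)|^2\le\frac4a\,q^{-i/2}\sum_{j\ge i}q^{j/2}\frac{\Delta_j^2}{\delta}.
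\]
We sum against $m$ and use $\sum_{i\le j}\delta q^{i/2}\le4q^{j/2}/a$ to obtain
\[
\sum_{z\in\Gamma}m_z|U(z)-U(w)|^2\le\Big(\frac4a+\frac{16}{a^2}\Big)D(U)\le\frac{20}aD(U).
\]
The lemma follows from $U(z)^2\le2|U(z)-U(w)|^2+2U(w)^2$.
\end{proof}

\end{document}
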